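\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\Pop}{{\mathbf P}}
\newcommand{\Qop}{{\mathbf Q}}
\newcommand{\Top}{{\mathbf T}}
\newcommand{\Mop}{{\mathbf M}}
\newcommand{\Aop}{{\mathbf A}}
\newcommand{\diff}{{\mathrm d}}
\newcommand{\diffA}{\mathrm{dA}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\e}{\mathrm e}
\newcommand{\imag}{\mathrm i}
\newcommand{\Ordo}{\mathrm O}
\newcommand{\ordo}{\mathrm o}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Weierstrass points and Hele-Shaw flow]
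{Weierstrass points of random linear series and Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a compact Riemann surface, the zeros of one random section of a line
bundle of high degree follow the curvature form, while the Weierstrass
points of the complete linear series follow the Arakelov measure. We
determine what happens in between, for a random linear series whose
dimension is a fraction $t$ of the degree. The limiting density of
Weierstrass points at $w$ is proportional to the Bergman kernel, evaluated
at $w$, of the \emph{Hele-Shaw domain} of area $t$ with source at $w$. The
fluctuations of smooth linear statistics are of order one and Gaussian, and
their covariance is expressed by the overlap of two Hele-Shaw domains. We
also obtain the continuum limit of the associated two-dimensional Toda
lattice for all times. Up to a null set, the limit is strong exactly where
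the Hele-Shaw domain is a disk less a polar set, and oscillations persist
everywhere else. Nothing is assumed about the smoothness or the topology of
the free boundaries.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weierstrass points between two limit laws}
Let $L$ be a holomorphic line bundle of degree $d$ on a compact Riemann
surface $X$ of genus $g$, and let $V$ be an $n$-dimensional space of
holomorphic sections of $L$. A point is a \emph{Weierstrass point} of the
linear series $V$ if some nonzero member of $V$ vanishes there to order at
least $n$. These points are the zeros of the Wronskian of a basis of $V$.
They form a divisor $W_V$ with
\begin{equation}\label{eq:degree}
\deg W_V=nd+n(n-1)(g-1).
\end{equation}

Two well-known theorems describe $W_V$ for large $d$. If $n=1$ and the
section is random, the points are equidistributed with respect to the
curvature of the metric which defines the ensemble. This is due to Shiffman
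and Zelditch \cite{SZ}. If $V$ consists of all sections and $g\ge1$, they
are equidistributed with respect to the Arakelov measure. This is due to
Mumford \cite{Mumford} and Neeman \cite{Neeman}. The first limit is local
and is given by the metric. The second is global and depends on the complex
structure alone.

Here we solve the distribution problem in the range between these two
theorems, where $n$ is proportional to $d$. The density at a point $w$ turns
out to be governed by a domain around $w$, which grows from a point to
almost all of $X$ as $n/d$ increases from $0$ to $1$. The same domains
describe the fluctuations of $W_V$. Since the expectations of $W_V$ for
consecutive values of $n$ solve the two-dimensional Toda equations, we are
also led to the continuum limit of that lattice, including the region where
the formal limit equation ceases to apply.

\subsection{Random linear series and Hele-Shaw domains}
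We write $\ddc=\frac{\imag}{2\pi}\partial\bar\partial$, and in a local
coordinate we put $\diffA=\frac{\imag}{2\pi}\diff z\wedge\diff\bar z$. Thus
$\ddc\log|z|^2=\delta_0$, and the unit disk has area $1$. We fix a smooth
positive area form $\omega$ on $X$ of total mass $1$, and an integer $a\ge1$
with
\begin{equation}\label{eq:a}
a\omega+\Ric\omega\ge\omega,
\end{equation}
where the Ricci form is normalized to have integral $2-2g$.

Any line bundle $L$ of degree $d$ carries a Hermitian metric with Chern form
$d\cdot\omega$, which is unique up to a constant factor. We let $\calH$ be
the space of holomorphic sections of $L$ with the norm
\[
\|s\|^2=\int_X|s|^2\,\omega .
\]
For large $d$ it has dimension $d-g+1$. A \emph{random linear series} of
dimension $n$ is a subspace $V\subset\calH$ drawn from the unitarily
invariant probability measure on the Grassmannian. Equivalently, $V$ is
spanned by $n$ independent standard complex Gaussian vectors in $\calH$. We
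regard $W_V$ as a measure, and write $\langle W_V,\psi\rangle$ for the sum
of a function $\psi$ over its points, with multiplicities.

For $w\in X$ and $0\le t\le1$, we consider the obstacle problem
\begin{equation}\label{eq:obst}
u_{t,w}:=\sup\big\{u:\ u\le0,\ \ \omega+\ddc u\ge t\delta_w\big\},
\end{equation}
where $u$ ranges over $\omega$-subharmonic functions on $X$. The
\emph{Hele-Shaw domain} with source $w$ at time $t$ is
\[
\Omega_{t,w}:=\{z\in X:\ u_{t,w}(z)<0\}.
\]
We use the following standard facts, for which we refer to the account of
Ross and Witt Nystr\"om \cite[Section~5]{RWN}. For $0<t<1$, the function
$u_{t,w}$ is $\omega$-subharmonic and continuous off $w$, the set
$\Omega_{t,w}$ is a connected open neighborhood of $w$, and
\begin{equation}\label{eq:HS}
\ddc u_{t,w}=t\delta_w-1_{\Omega_{t,w}}\,\omega,
\qquad \omega(\Omega_{t,w})=t.
\end{equation}
The domain may have holes, handles and singular boundary points.

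We need two conformal invariants of a domain $\Omega\subset X$ whose
complement is not polar. Its Green function $G_\Omega(\cdot,\zeta)$ is the
largest negative subharmonic function on $\Omega$ whose Riesz measure
dominates $\delta_\zeta$. In a coordinate we write
\[
G_\Omega(z,\zeta)=\log|z-\zeta|^2+R_\Omega(z,\zeta),
\]
where $R_\Omega$ is symmetric and harmonic in each variable. The
\emph{capacity} is given by $c_\Omega(w)^2=\exp R_\Omega(w,w)$. The
\emph{Bergman kernel} $B_\Omega(w)$ is the supremum of $|f(w)|^2$ over the
holomorphic one-forms $\alpha$ on $\Omega$ with
$\frac{\imag}{2\pi}\int_\Omega\alpha\wedge\bar\alpha\le1$, where
$\alpha=f\,\diff z$ near $w$. By Schiffer's formula \cite{SchS,Suita},
\begin{equation}\label{eq:schiffer}
B_\Omega(w)=\partial_z\partial_{\bar\zeta}R_\Omega(z,\zeta)\big|_{z=\zeta=w}.
\end{equation}
Both $B_\Omega\,\diffA$ and $c_\Omega^2\,\diffA$ are independent of the
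coordinate. We abbreviate
\[
B(t,w):=B_{\Omega_{t,w}}(w),\qquad c(t,w):=c_{\Omega_{t,w}}(w),\qquad
\beta_t:=B(t,w)\,\diffA(w).
\]
Note that in the measure $\beta_t$, the domain moves with the point of
evaluation. The extremal definition of the Bergman kernel also makes sense
for $\Omega=X$. It gives a form $\beta_X$ of mass $g$, and $\beta_X/g$ is
the Arakelov measure.

\subsection{Earlier work on Wronskians and on dispersionless limits}
Olsen \cite{Olsen} showed that the higher order Weierstrass points of a
curve are dense, and the theorem of Mumford and Neeman refined this to
equidistribution. Amini \cite{Amini} proved a non-Archimedean counterpart,
and Richman \cite{Richman} a tropical one. These results concern complete
series. On the random side, the case $n=2$ amounts to the critical points of
a random branched covering of the sphere; see Gayet and Welschinger
\cite{GW} and Ancona \cite{Ancona}. For $n=1$, asymptotic normality of
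smooth linear statistics goes back to Sodin and Tsirelson \cite{ST} and to
Shiffman and Zelditch \cite{SZ2}. Zeros of determinants with independent
Gaussian analytic entries were studied by Krishnapur \cite{Krishnapur}. We
have not found a limit theorem, or a conjectured limit, for random
Wronskians with $n/d\to t\in(0,1)$.

The link between high order vanishing and the problem \eqref{eq:obst} is
well established when the point $w$ is fixed. Berman \cite{Berman} found the
limiting density of partial Bergman kernels. The logarithmic asymptotics of
extremal leading coefficients is an instance of the Chebyshev transform of
Witt Nystr\"om \cite{WN}. Hedenmalm and Wennman \cite{HW} call the extremal
functions \emph{root functions}, and expand them to all orders in the plane,
for simply connected domains with real-analytic boundary. We use their
orthonormal basis of root functions, and their technique of correcting a
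function which is holomorphic on the off-spectral domain by a
$\bar\partial$-equation with data in the contact set. Their expansion is not
available to us, since we must integrate over all sources and all times.

Wiegmann and Zabrodin \cite{WZ} observed that the second derivatives of the
electrostatic energy of a smooth plane domain, taken with respect to its
harmonic moments, generate the Green function. They also showed that this
energy solves the dispersionless Toda hierarchy. Krichever, Marshakov and
Zabrodin \cite{KMZ} treated smooth multiply connected domains.
Proposition~\ref{prop:hessian} below is a formula of the same kind, proved
without any regularity of the boundary.

In one space dimension, weak limits of dispersive integrable systems past
the breaking time are described by the theory of Lax and Levermore
\cite{LL}, which Deift and McLaughlin \cite{DM} carried out for the Toda
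chain. Much less is known in $2+1$ dimensions. Klein and Roidot \cite{KR},
who studied other real forms of the two-dimensional Toda lattice
numerically, pointed to the lack of analytic results on dispersive shocks in
that setting.

\subsection{The distribution of Weierstrass points}
Our first main result gives the mean distribution, uniformly in $n$ and in
the line bundle.

\begin{thm}\label{thm:main}
There are constants $C$ and $d_0$, depending only on $X$, $\omega$ and $a$,
with the following property. Let $L$ have degree $d\ge d_0$, and let $V$ be
a random linear series of dimension $n$, where $1\le n\le d-a$. Then for all
real $\psi\in C^2(X)$,
\begin{align}
\Big|\E\langle W_V,\psi\rangle-n^2\int_X\psi\,\beta_{n/d}\Big|
&\le Cn\log d\;\|\psi\|_{C^2},\label{eq:mean}\\
\Var\langle W_V,\psi\rangle&\le C\log(2n)\,\|\psi\|_{C^2}^2.\label{eq:var}
\end{align}
Suppose that one such series is given for each $d$, and that $n/d\to t$,
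where $t<1$ if $g=0$. Then, almost surely, $W_V/\deg W_V$ converges weakly
to the probability measure
\[
\mu_t=\begin{cases}
\omega,& t=0,\\[2pt]
\dfrac{t}{1+(g-1)t}\;B_{\Omega_{t,w}}(w)\,\diffA(w),&0<t<1,\\[8pt]
\beta_X/g,&t=1.
\end{cases}
\]
The measure $\mu_t$ depends weakly continuously on $t$.
\end{thm}

\noindent{\sc Comments on the theorem.}
{\sc(a)} The endpoints are the two classical limits. The restriction
$n\le d-a$ leaves out a bounded number of dimensions, so we do not give a new
proof of the Mumford--Neeman theorem itself.

\noindent{\sc(b)} The theorem contains the identity
\begin{equation}\label{eq:sumrule}
\int_XB_{\Omega_{t,w}}(w)\,\diffA(w)=\frac1t+g-1,\qquad 0<t<1,
\end{equation}
valid for every area form $\omega$.

\noindent{\sc(c)} If $\omega$ is hyperbolic, then $\mu_t$ coincides with
$\omega$ on the set of centers of embedded geodesic disks of area $t$; see
Subsection~\ref{ss:const}. The passage to the Arakelov measure therefore
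starts only at a positive value of $t$.

\subsection{Gaussian fluctuations}
Although $W_V$ has of the order of $d^2$ points, its centered smooth
statistics converge without normalization.

\begin{thm}\label{thm:clt}
Let $d\to+\infty$ and $n/d\to t\in(0,1)$. For real $\psi\in C^2(X)$, the
variable $\langle W_V,\psi\rangle-\E\langle W_V,\psi\rangle$ converges in law
to a centered Gaussian variable with variance
\[
\Sigma_t(\psi)=\int_X\int_X
\log\frac{t}{\omega(\Omega_{t,w}\setminus\Omega_{t,\zeta})}\;
\ddc\psi(w)\,\ddc\psi(\zeta).
\]
The integral converges absolutely, and it is positive unless $\psi$ is
constant. Moreover, $\Var\langle W_V,\psi\rangle\to\Sigma_t(\psi)$.
\end{thm}

\subsection{The continuum limit of the Toda lattice}
In a coordinate disk $D$, we write $\E W_V=r_n(w)\,\diffA(w)$ when
$\dim V=n$. As we recall in Subsection~\ref{ss:wronsk}, this is the metric
induced by the curve of osculating $n$-dimensional subspaces of the Kodaira
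embedding. The Pl\"ucker formulas give
\begin{equation}\label{eq:toda}
\partial_w\partial_{\bar w}\log r_n=r_{n+1}-2r_n+r_{n-1},\qquad r_0=0,
\end{equation}
for $1\le n<d-a$. This is the two-dimensional Toda lattice, in which we
think of $n$ as time. We put
\[
\varrho_d(t,w):=d^{-2}\,r_{\lceil td\rceil}(w).
\]
A formal passage to the limit in \eqref{eq:toda} gives the dispersionless
Toda equation
\begin{equation}\label{eq:dtoda}
\partial_t^2\varrho=\partial_w\partial_{\bar w}\log\varrho .
\end{equation}
This is a nonlinear wave equation, with the initial conditions $\varrho=0$
and $\partial_t\varrho\,\diffA=\omega$. The formal argument requires that
the logarithm commute with the limit, and our third result says exactly
where it does.

A domain is said to be of \emph{disk type} if it is conformally equivalent
to the unit disk less a relatively closed polar set, possibly empty. We let
$\calD$ be the set of $(t,w)\in(0,1)\times D$ for which $\Omega_{t,w}$ is of
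disk type.

\begin{thm}\label{thm:toda}
Let $K\subset(0,1)\times D$ be compact, and let $d\to+\infty$.
\begin{enumerate}[\rm(i)]
\item For large $d$, the functions $\log\varrho_d$ are uniformly bounded on
$K$. In the weak-star topology of $L^\infty(K)$,
\[
\varrho_d\to t^2B(t,w),\qquad \log\varrho_d\to\log\big(t^2c(t,w)^2\big).
\]
\item On $K\cap\calD$ we have $\varrho_d\to t^2c^2$ in $L^p$, for every
$p<+\infty$.
\item No subsequence of $\varrho_d$ converges in measure on a subset of
$K\setminus\calD$ of positive measure.
\end{enumerate}
The limits satisfy
$\partial_t^2(t^2B)=\partial_w\partial_{\bar w}\log(t^2c^2)$ in the sense of
distributions on $(0,1)\times D$. In the interior of $\calD$ this is
\eqref{eq:dtoda}.
\end{thm}

\noindent{\sc Comments on the theorem.}
{\sc(a)} Apart from the factor $t^2$, the Bergman kernel is the local
arithmetic mean of the lattice, and the squared capacity is its local
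geometric mean. For Hele-Shaw domains, Suita's inequality
$c_\Omega^2\le B_\Omega$ thus appears as the inequality between these two
means. Suita's inequality was proved by B\l ocki \cite{Blocki} in the plane
and by Guan and Zhou \cite{GZ} in general. Our proof of (iii) relies on the
description of the equality case in \cite{GZ}.

\noindent{\sc(b)} For a flat or hyperbolic metric, the oscillations at $w$
begin exactly when the geodesic disk of area $t$ about $w$ ceases to be
embedded (Subsection~\ref{ss:const}). We do not describe the local form of
the oscillations.

\subsection{An outline of the proofs}
Section~\ref{s:HS} is pure potential theory. When the source and the time
are perturbed, the maximum principle gives a majorant of the new solution in
terms of the Green function of the old domain. The majorant is smooth in the
parameters and touches the solution, so it determines the derivatives
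wherever they exist. This takes the place of Hadamard's variational formula.
In Section~\ref{s:root}, we express the expected Weierstrass divisor by the
leading coefficients of root functions, and prove Theorems~\ref{thm:main}
and~\ref{thm:toda}. In Section~\ref{s:clt}, we write the logarithm of the
Wronskian as a martingale. Its covariance at two points obeys an approximate
Riccati recursion, whose solution gives the kernel of
Theorem~\ref{thm:clt}.

\medskip
\noindent{\sc Conventions.}
Local statements refer to one of finitely many coordinate disks covering
$X$, each relatively compact in a larger one. There we fix a smooth function
$\phi$ with $\ddc\phi=\omega$, and a holomorphic frame of $L$ of squared
length $\e^{-d\phi}$. Taylor coefficients of sections are taken in this
frame. Constants never depend on $L$, $d$ or $n$.

\section{Hele-Shaw flow with a moving source}\label{s:HS}

\subsection{Uniform estimates for the obstacle problem}
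Let $E(z,w)$ be the symmetric Green function of $(X,\omega)$. It satisfies
$\ddc E(\cdot,w)=\delta_w-\omega$, and $E(z,w)-\log|z-w|^2$ is smooth near
the diagonal. We put
\[
E_w:=E(\cdot,w)-\max_XE(\cdot,w),\qquad v_{t,w}:=u_{t,w}-tE_w .
\]
Since $u_{0,w}=0$ and $u_{1,w}=E_w$, we have $v_{0,w}=v_{1,w}=0$. We also put
$\ell(x)=x\log(\e/x)$, which is increasing on $[0,1]$.

\begin{lem}\label{lem:v}
The functions $v_{t,w}$ are uniformly Lipschitz on $X$. They are
nonnegative, and $|v_{t,w}-v_{s,w}|\le C\ell(|t-s|)$ for $s,t\in[0,1]$ and
$w\in X$.
\end{lem}

\begin{proof}
Let $0<t<1$ and $\Omega=\Omega_{t,w}$. By \eqref{eq:HS},
\begin{equation}\label{eq:ddcv}
\ddc v_{t,w}=(t-1_\Omega)\,\omega
=\big(1_{X\setminus\Omega}-(1-t)\big)\,\omega .
\end{equation}
Up to a constant, $v_{t,w}(z)$ is the integral of $E(z,\cdot)$ against this
form. As the gradient of $E$ is integrable, the Lipschitz bound follows. For
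every Borel set $A$ we have $\int_A|E(z,\cdot)|\,\omega\le C\ell(\omega(A))$,
so the oscillation of $v_{t,w}$ is at most $C\ell(\min\{t,1-t\})$. The
function $tE_w$ competes in \eqref{eq:obst}. Hence $v_{t,w}\ge0$, with
equality where $E_w=0$, and so
\[
0\le v_{t,w}\le C\ell(\min\{t,1-t\}).
\]
Convex combinations of competitors are competitors, so $v_{t,w}$ is concave
in $t$. Its increment over an interval of length $h$ therefore lies between
its increments over $[1-h,1]$ and over $[0,h]$. Both are $\Ordo(\ell(h))$.
\end{proof}

In particular $u_{t,w}\le tE_w+C$. Thus $\Omega_{t,w}$ contains a disk of
fixed radius about $w$ as long as $t$ is bounded away from $0$. The next
lemma gives a disk in the complement.

\begin{lem}\label{lem:bulk}
For $t_1\in(0,1)$ there is $\epsilon>0$ such that $u_{t,w}=0$ on
$\{E_w\ge-\epsilon\}$, for all $t\le t_1$ and $w\in X$.
\end{lem}

\begin{proof}
The function $E_w$ is nonpositive, and its second derivatives are uniformly
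bounded in a uniform neighborhood of $\{E_w\ge-1\}$. By Taylor's formula,
\[
\tfrac{\imag}{2\pi}\,\partial E_w\wedge\bar\partial E_w\le C_0|E_w|\,\omega
\qquad\text{on }\{E_w\ge-1\}.
\]
Since $\int_0^1\diff x/x$ diverges, we can find $\epsilon>0$ and a smooth
function $\chi$ on $(-\infty,0]$ with $\chi=0$ on $[-\epsilon,0]$ and
$\chi'=t_1$ on $(-\infty,-1]$, such that $0\le\chi'\le t_1$ and
$C_0|x\chi''(x)|\le1-t_1$. Then $\chi(E_w)\le0$, and
\[
\omega+\ddc\chi(E_w)=t_1\delta_w+(1-\chi'(E_w))\,\omega
+\chi''(E_w)\tfrac{\imag}{2\pi}\,\partial E_w\wedge\bar\partial E_w
\ge t_1\delta_w .
\]
Hence $\chi(E_w)\le u_{t,w}\le0$ for $t\le t_1$.
\end{proof}

\subsection{Comparison by means of the Green function}
The dependence on $(t,w)$ is controlled by the following inequalities.

\begin{lem}\label{lem:comp}
Let $s,t\in(0,1)$, let $\Omega=\Omega_{t,w}$, and let $\zeta\in\Omega$. On
$\Omega$ we have
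\begin{gather}
u_{s,\zeta}\le u_{t,w}-tG_\Omega(\cdot,w)+sG_\Omega(\cdot,\zeta),
\label{eq:comp}\\
E_\zeta-(1-t)^{-1}v_{t,w}\le G_\Omega(\cdot,\zeta).\label{eq:Glow}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:HS}, the function
$q=u_{s,\zeta}-u_{t,w}+tG_\Omega(\cdot,w)$ is subharmonic on $\Omega$, with
$\ddc q\ge s\delta_\zeta$. At $\partial\Omega$ the term $u_{t,w}$ tends to
$0$, and the other two terms are nonpositive. So $q\le0$, and the extremal
property of the Green function gives $q\le sG_\Omega(\cdot,\zeta)$. The
left-hand side of \eqref{eq:Glow} is nonpositive, and by \eqref{eq:ddcv} its
Riesz measure on $\Omega$ is $\delta_\zeta$. The extremal property applies
once more.
\end{proof}

For $z$ and $w$ in a coordinate disk, we introduce
\begin{gather*}
U_{t,w}(z):=\phi(z)+u_{t,w}(z)-t\log|z-w|^2,\\
\gamma(t,w):=U_{t,w}(w),\qquad p(t,w):=\partial_zU_{t,w}(z)\big|_{z=w}.
\end{gather*}
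By \eqref{eq:HS}, $U_{t,w}$ is harmonic at the points of $\Omega_{t,w}$. By
Lemma~\ref{lem:v}, it is bounded and Lipschitz in $z$, uniformly in $t$ and
$w$. In particular $\gamma$ and $p$ are bounded. The same lemma gives
\begin{equation}\label{eq:modulus}
|\gamma(t,w)-\gamma(s,w)|\le C\ell(|t-s|),\qquad \gamma(0,w)=\phi(w).
\end{equation}

\begin{lem}\label{lem:deriv}
For fixed $z$, the value $u_{t,w}(z)$ is continuous in $(t,w)$ for $0<t<1$
and $w\ne z$. The functions $\gamma$ and $p$ are locally Lipschitz in
$(t,w)$ for $0<t<1$, and almost everywhere
\begin{equation}\label{eq:deriv}
\partial_t\gamma=\log c^2,\qquad \partial_w\gamma=\partial_t(tp).
\end{equation}
For every $t\in(0,1)$, we have $\partial_{\bar w}p=tB$ for almost all $w$.
\end{lem}

\begin{proof}
Fix $(t_0,w_0)$ with $0<t_0<1$. Choose an interval $I\Subset(0,1)$ about
$t_0$ and a disk $D_0$ about $w_0$, so small that the concentric disk $3D_0$
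lies in $\Omega=\Omega_{t,w}$ for all $(t,w)\in I\times D_0$. By
\eqref{eq:Glow} and the inequality $G_\Omega\le G_{3D_0}$, the functions
$R_\Omega$ are uniformly bounded on $2D_0\times2D_0$. They are separately
harmonic, so their derivatives are uniformly bounded on $D_0\times D_0$. For
$z\in D_0$ and $(s,\zeta)\in I\times D_0$, the inequality \eqref{eq:comp}
reads
\begin{equation}\label{eq:support}
U_{s,\zeta}(z)-U_{t,w}(z)\le sR_\Omega(z,\zeta)-tR_\Omega(z,w).
\end{equation}
The roles of $(t,w)$ and $(s,\zeta)$ may be interchanged, and therefore
\[
\sup_{D_0}|U_{s,\zeta}-U_{t,w}|\le C\big(|s-t|+|\zeta-w|\big).
\]
Since these differences are harmonic, $\gamma$ and $p$ are locally
Lipschitz.

If $z\ne w_0$ is given, we may assume that $z\notin3D_0$. When $z\in\Omega$,
the function $G_\Omega(z,\cdot)$ is harmonic and uniformly bounded on
$2D_0$, so \eqref{eq:comp} gives
$u_{s,\zeta}(z)-u_{t,w}(z)\le C(|s-t|+|\zeta-w|)$. When $z\notin\Omega$, the
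left-hand side is nonpositive. By symmetry we obtain the asserted
continuity.

By Rademacher's theorem, almost every $(t,w)$ is a point of
differentiability of $(s,\zeta)\mapsto U_{s,\zeta}(z)$ for all $z$ in a
countable dense subset of $D_0$. The two sides of \eqref{eq:support} agree
at $(s,\zeta)=(t,w)$, so they have the same differential there. The
difference quotients are uniformly bounded harmonic functions of $z$. Hence
they converge locally uniformly on $D_0$, together with all derivatives in
$z$. In this sense,
\[
\partial_tU_{t,w}(z)=R_\Omega(z,w),\qquad
\partial_wU_{t,w}(z)=t\,\partial_\zeta R_\Omega(z,w),
\]
and likewise for $\partial_{\bar w}$. We apply the chain rule, and use that
$U_{t,w}$ is harmonic. With $R_\Omega$ and its derivatives evaluated at
$(w,w)$, we find
\[
\partial_t\gamma=R_\Omega,\qquad
\partial_w\gamma=p+t\,\partial_\zeta R_\Omega,\qquad
\partial_tp=\partial_zR_\Omega,\qquad
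\partial_{\bar w}p=t\,\partial_z\partial_{\bar\zeta}R_\Omega .
\]
As $R_\Omega$ is symmetric, $\partial_zR_\Omega=\partial_\zeta R_\Omega$ on
the diagonal, which gives \eqref{eq:deriv}. For the last assertion we keep
$t$ fixed, apply Rademacher's theorem in $w$ alone, and use
\eqref{eq:schiffer}.
\end{proof}

\subsection{The free energy}
We define
\[
F(t,w):=\int_0^t\gamma(s,w)\,\diff s,\qquad 0\le t\le1 .
\]

\begin{prop}\label{prop:hessian}
For every $t\in(0,1)$, the function $F(t,\cdot)$ is locally $C^{1,1}$, and
\[
\ddc F(t,\cdot)=t^2\beta_t .
\]
Moreover, $\partial_t^2F=\log c^2$ in the sense of distributions.
\end{prop}

\begin{proof}
We integrate the second identity of \eqref{eq:deriv} over an interval
$[\epsilon,t]$. By Fubini's theorem, as distributions in $w$,
\[
\partial_w\big(F(t,\cdot)-F(\epsilon,\cdot)\big)
=t\,p(t,\cdot)-\epsilon\,p(\epsilon,\cdot).
\]
Since $\gamma$ and $p$ are bounded, we may let $\epsilon\to0$ and obtain
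$\partial_wF=tp$. The assertions now follow from Lemma~\ref{lem:deriv}.
\end{proof}

\section{Root functions and Wronskians}\label{s:root}

\subsection{The leading coefficients}
Throughout, $d$ is large and $m:=d-a$. Let $\calH_{n,w}\subset\calH$ consist
of the sections which vanish to order at least $n$ at $w$, and put
\[
\kappa_n(w):=\max\big\{|s^{(n)}(w)/n!|^2:\ s\in\calH_{n,w},\ \|s\|\le1\big\}.
\]
When $\kappa_n(w)>0$, a maximizer is a unit vector spanning
$\calH_{n,w}\ominus\calH_{n+1,w}$. Up to a unimodular factor, it is the root
function of order $n$ at $w$, in the terminology of \cite{HW}.

Let $b=\sum_j|e_j|^2$ be the Bergman density, where $\{e_j\}$ is an
orthonormal basis of $\calH$. The sub-mean value inequality on disks of
radius $d^{-1/2}\log d$ gives the familiar uniform bound
$b\le(1+\ordo(1))d$. Since $\int b\,\omega=d-g+1$, it follows that
\begin{equation}\label{eq:density}
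b\le Cd,\qquad b/d\to1\quad\text{in }L^1(\omega).
\end{equation}
If $s\in\calH_{n,w}$ has norm $1$, then $d^{-1}\log(|s|^2/Cd)$ competes in
\eqref{eq:obst} with $t=n/d$. Thus
\begin{equation}\label{eq:growth}
|s|^2\le Cd\,\exp(d\,u_{n/d,w}),\qquad s\in\calH_{n,w},\ \|s\|=1 .
\end{equation}

For lower bounds we use H\"ormander's estimate with singular weights
\cite{Demailly}, in the following form. Suppose that $\Psi$ is
quasi-subharmonic, and that $d\cdot\omega+\ddc\Psi+\Ric\omega\ge\lambda\omega$
for a positive continuous function $\lambda$. Then for each $L$-valued
$(0,1)$-form $\eta$, the equation $\bar\partial\xi=\eta$ has a solution with
\[
\int_X|\xi|^2\e^{-\Psi}\omega\le C\int_X\lambda^{-1}|\eta|^2\e^{-\Psi}\omega,
\]
provided that the right-hand side is finite.

\begin{lem}\label{lem:dbar}
Let $k$ be an integer with $1\le k\le m$, and put $\Psi=m\,u_{k/m,w}$. Let
$\eta$ be a smooth $L$-valued $(0,1)$-form which vanishes near $w$. Then
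$\bar\partial\xi=\eta$ has a solution $\xi$ which depends linearly on
$\eta$, vanishes to order at least $k$ at $w$, and satisfies
\[
\|\xi\|^2\le C\int_X|\eta|^2\e^{-\Psi}\omega .
\]
If $\Psi=0$ near the support of $\eta$, then $\|\xi\|^2\le Cd^{-1}\|\eta\|^2$.
\end{lem}

\begin{proof}
By \eqref{eq:a},
\[
d\cdot\omega+\ddc\Psi+\Ric\omega\ge\omega+m(\omega+\ddc u_{k/m,w}).
\]
We may thus take $\lambda=1$. In the second case we may take $\lambda\ge1$
with $\lambda=m$ on the support of $\eta$. Let $\xi$ be the solution of least
weighted norm. As $\Psi\le0$, the weighted norm dominates $\|\xi\|$. Near
$w$ the solution is holomorphic and $\e^{-\Psi}\asymp|z-w|^{-2k}$, which
forces the vanishing.
\end{proof}

\begin{prop}\label{prop:kappa}
Uniformly in $w$ and in $0\le n<m$, we have
\[
\log\kappa_n(w)=d\,\gamma(n/d,w)+\Ordo(\log d).
\]
\end{prop}

\begin{proof}
For the upper bound, divide \eqref{eq:growth} by $|z-w|^{2n}$ and let
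$z\to w$. For the lower bound, take $k=n+1$ in Lemma~\ref{lem:dbar}, and
write $\gamma=\gamma(n/d,w)$. We have
\[
d\phi+\Psi=a\phi+mU_{k/m,w}+k\log|z-w|^2,
\]
and $k/m-n/d=\Ordo(1/d)$. The uniform bounds for $U_{t,w}$ and
\eqref{eq:modulus} show that
\begin{equation}\label{eq:annulus}
|z-w|^{2n}\e^{-d\phi-\Psi}\le d^{C}\e^{-d\gamma},
\qquad 1/d\le|z-w|\le2/d .
\end{equation}
Let $\sigma$ be the section $\chi(z)(z-w)^n$. Here $0\le\chi\le1$ is a
cut-off which equals $1$ for $|z-w|\le1/d$, vanishes for $|z-w|\ge2/d$, and
has gradient $\Ordo(d)$. On the support of $\chi$, the function
$|z-w|^{2n}\e^{-d\phi}$ is at most a constant times its value at a point
with $|z-w|=2/d$. As $\Psi\le0$, it follows from \eqref{eq:annulus} that
\[
\|\sigma\|^2+\int_X|\bar\partial\sigma|^2\e^{-\Psi}\omega\le d^C\e^{-d\gamma}.
\]
Solve $\bar\partial\xi=\bar\partial\sigma$ by Lemma~\ref{lem:dbar}. Then
$\sigma-\xi$ lies in $\calH_{n,w}$, has $n$-th Taylor coefficient $1$, and
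has squared norm at most $d^C\e^{-d\gamma}$.
\end{proof}

\subsection{The expected Weierstrass divisor}\label{ss:wronsk}
Let $1\le n\le m$. We write $\Pop_w$ for the orthogonal projection of
$\calH$ onto $\calH\ominus\calH_{n,w}$, and $J_w:\calH\to\C^n$ for the map
which gives the first $n$ Taylor coefficients at $w$. By
Proposition~\ref{prop:kappa}, the root functions of orders $0,\dots,n-1$
exist. They form an orthonormal basis of the range of $\Pop_w$, in which
$J_w$ is triangular. Hence
\[
\tau_n(w):=\det(J_wJ_w^*)=\kappa_0(w)\cdots\kappa_{n-1}(w).
\]
Let $V$ be spanned by independent standard Gaussian vectors
$s_1,\dots,s_n$. Since $J_w=J_w\Pop_w$, the Wronskian satisfies
\[
\log|\det(J_ws_1,\dots,J_ws_n)|^2=\log\tau_n(w)+Y(w),
\]
where
\[
Y(w):=\log\det\big(\langle\Pop_ws_i,s_j\rangle\big)_{i,j=1}^n .
\]
The function $Y$ is defined on all of $X$. By the Poincar\'e--Lelong
formula,
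\begin{equation}\label{eq:PL}
W_V=\ddc\log\tau_n+\ddc Y .
\end{equation}

We use the classical factorization of a Gaussian Gram determinant
\cite{Goodman}. Put $\Qop_n(w)=\Pop_w$. For $k=n,\dots,1$, let
$\Qop_{k-1}(w)$ be the projection onto the orthogonal complement of
$\Qop_k(w)s_k$ in the range of $\Qop_k(w)$. Almost surely $\Qop_k(w)$ has
rank $k$, and it depends only on $s_{k+1},\dots,s_n$. The Gram--Schmidt
process gives
\begin{equation}\label{eq:GS}
Y(w)=\sum_{k=1}^n\log\Gamma_k(w),\qquad
\Gamma_k(w):=\|\Qop_k(w)s_k\|^2 .
\end{equation}
Given $s_{k+1},\dots,s_n$, the variable $\Gamma_k(w)$ has the Gamma
distribution with shape $k$. Recall that
\begin{equation}\label{eq:gamma}
\Var\Gamma_k=k,\qquad \operatorname{Cov}(\Gamma_k,\log\Gamma_k)=1,\qquad
\Var\log\Gamma_k=\sum_{j\ge k}\frac1{j^2}\le\frac1k+\frac1{k^2}.
\end{equation}
In particular the law of $Y(w)$ does not depend on $w$. So \eqref{eq:PL}
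gives $\E W_V=\ddc\log\tau_n$, and
\begin{equation}\label{eq:centered}
\langle W_V,\psi\rangle-\E\langle W_V,\psi\rangle=\int_X(Y-\E Y)\,\ddc\psi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We sum the estimate of Proposition~\ref{prop:kappa}, and compare the sum
with an integral by means of \eqref{eq:modulus}. This gives
\[
\log\tau_n(w)=d^2F(n/d,w)+\Ordo(n\log d).
\]
By Proposition~\ref{prop:hessian}, $d^2\,\ddc F(n/d,\cdot)=n^2\beta_{n/d}$.
A partition of unity now yields \eqref{eq:mean}. By \eqref{eq:GS} and
\eqref{eq:gamma} we have $\Var Y(w)\le C\log(2n)$. So \eqref{eq:var} follows
from \eqref{eq:centered} and Minkowski's inequality.

By \eqref{eq:modulus}, the function $F(t,\cdot)/t$ depends continuously on
$t$ in the uniform norm, and tends to $\phi$ as $t\to0$. Hence $t\beta_t$ is
weakly continuous on $(0,1)$, and tends to $\omega$ as $t\to0$. We take
$\psi=1$ in \eqref{eq:mean}, let $n/d\to t\in(0,1)$, and compare with
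\eqref{eq:degree}. This proves \eqref{eq:sumrule}. Restriction of one-forms
from $X$ to $\Omega_{t,w}$ shows that $\beta_t\ge\beta_X$, and by
\eqref{eq:sumrule} the difference has mass $1/t-1$. Thus
$t\beta_t\to\beta_X$ as $t\to1$.

It follows that $\mu_t$ is a weakly continuous family of probability
measures, and that $\E W_V/\deg W_V\to\mu_t$ when $n/d\to t$. In the cases
considered, $\deg W_V\asymp nd$. So the variance of
$\langle W_V,\psi\rangle/\deg W_V$ is $\Ordo(d^{-2})$, which is summable. We
conclude by the Borel--Cantelli lemma, applied to a countable dense set of
functions $\psi$.
\end{proof}

\subsection{Multipliers and $\bar\partial$-surgery}
For the remaining theorems we need two estimates which do not follow from
Proposition~\ref{prop:kappa}. Both come from multiplying sections by
functions that are holomorphic outside a small disk in the contact set. For
a bounded function $f$, we let $\Top_f$ be the Toeplitz operator on $\calH$
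with symbol $f$. We also put
\[
\theta_d(w,\zeta):=n^{-1}\tr(\Pop_w\Pop_\zeta)\in[0,1],
\]
so that $\|\Pop_w-\Pop_\zeta\|_{\HS}^2=2n(1-\theta_d(w,\zeta))$ in the
Hilbert--Schmidt norm.

\begin{prop}\label{prop:surgery}
Let $0<\delta<\frac12$ and $w_0\in X$. There are a disk $D_0$ about $w_0$
and a constant $C$ such that, for large $d$, for
$\delta d\le n\le(1-\delta)d$ and for $w,\zeta\in D_0$,
\begin{gather}
C^{-1}\le\kappa_n(w)/\kappa_{n-1}(w)\le C,\label{eq:ratio}\\
|w-\zeta|^2\le C\big(1-\theta_d(w,\zeta)\big)+Cd^{-1}.\label{eq:separ}
\end{gather}
\end{prop}

\begin{proof}
Choose $x_0$ with $E_{w_0}(x_0)=0$. By Lemma~\ref{lem:bulk}, there are disks
$\Delta\ni x_0$ and $D_0\ni w_0$, with disjoint closures, such that
$u_{t,w}=0$ on $\Delta$ for $t\le1-\delta/2$ and $w\in D_0$. We shrink $D_0$
below when needed. Let $\chi$ be a smooth function which vanishes near $x_0$
and equals $1$ outside a compact subset of $\Delta$.

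Suppose that $f$ is meromorphic on $X\setminus\{x_0\}$, with no poles except
possibly at $w$, and that $|f|\le C$ on the support of $\bar\partial\chi$.
Let $s\in\calH$ be such that $fs$ has no pole at $w$. We apply
Lemma~\ref{lem:dbar} with $k=n+1$ and $\eta=fs\,\bar\partial\chi$. For large
$d$ we have $k/m\le1-\delta/2$, so that $\Psi=0$ on $\Delta$. We obtain a
section $\xi$ with
\begin{equation}\label{eq:surgery}
\chi fs-\xi\in\calH,\qquad \|\xi\|\le Cd^{-1/2}\|s\|,\qquad
\xi(z)=\Ordo(|z-w|^{n+1}).
\end{equation}

The surface $X\setminus\{x_0\}$ is Stein, so it carries a holomorphic
function $f_0$ with $f_0'(w_0)\ne0$. Take $f=f_0-f_0(w)$, and let $s$ be the
root function of order $n-1$. The section \eqref{eq:surgery} has bounded
norm and lies in $\calH_{n,w}$. Its $n$-th Taylor coefficient has squared
modulus $|f_0'(w)|^2\kappa_{n-1}(w)$. This gives the lower bound in
\eqref{eq:ratio}.

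Next we solve the first Cousin problem on $(X\setminus\{x_0\})\times D_0$.
It provides a meromorphic function of $(z,w)$ whose only singularity is the
principal part $1/(z-w)$ on the diagonal. Let $f$ be this function for fixed
$w$, and let $s$ be the root function of order $n$. By \eqref{eq:growth} and
Lemma~\ref{lem:v}, we have $|s(z)|^2\le Cd\,(C|z-w|)^{2n}$ near $w$. So the
integral of $|fs|^2$ over a small fixed disk about $w$ is bounded. Outside
that disk $\chi f$ is uniformly bounded. The section \eqref{eq:surgery} thus
has bounded norm. It lies in $\calH_{n-1,w}$, and its Taylor coefficient of
order $n-1$ has squared modulus $\kappa_n(w)$. This gives the upper bound.

Finally, take $f=f_0$ and let $s$ vary in $\calH$. Then \eqref{eq:surgery}
defines a linear operator $\Mop$ on $\calH$, with
$\|\Mop-\Top_{\chi f_0}\|\le Cd^{-1/2}$. It preserves $\calH_{n,w}$. On the
space of jets $\calH/\calH_{n,w}$ it acts as multiplication by $f_0$, which
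is triangular with diagonal entries $f_0(w)$. Therefore
$\tr(\Pop_w\Mop)=nf_0(w)$, and
\[
\tr(\Pop_w\Top_{\chi f_0})=nf_0(w)+\Ordo(d^{1/2}).
\]
We subtract the same formula for $\zeta$. Since
$\|\Top_{\chi f_0}\|_{\HS}\le Cd^{1/2}$, the Cauchy--Schwarz inequality gives
\[
n|f_0(w)-f_0(\zeta)|\le Cd\big(1-\theta_d(w,\zeta)\big)^{1/2}+Cd^{1/2}.
\]
As $f_0'(w_0)\ne0$, this implies \eqref{eq:separ}.
\end{proof}

\subsection{Weak and strong limits of the lattice}
Let $\mathbf e$ be the vector formed by an orthonormal basis of $\calH$,
written in the local frame. Put
$\Lambda_n=\|\mathbf e\wedge\mathbf e'\wedge\dots\wedge\mathbf e^{(n-1)}\|^2$
and $\Lambda_0=1$. The infinitesimal Pl\"ucker formula
\cite[Chapter~2, Section~4]{GH} states that
\[
\partial_w\partial_{\bar w}\log\Lambda_n=\Lambda_{n-1}\Lambda_{n+1}/\Lambda_n^2 .
\]
Since $\Lambda_n=\tau_n\prod_{j<n}(j!)^2$, the left-hand side is $r_n$. This
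gives \eqref{eq:toda}, and also
\begin{equation}\label{eq:rn}
r_n=n^2\kappa_n/\kappa_{n-1},\qquad 1\le n<m .
\end{equation}

We shall use the theorem of Guan and Zhou \cite{GZ} on Suita's conjecture.
It says that $c_\Omega^2\le B_\Omega$ on every open Riemann surface $\Omega$
with a Green function, and that equality holds at a given point if and only
if $\Omega$ is of disk type. Thus $\calD$ is the set where $B=c^2$.

\begin{proof}[Proof of Theorem~\ref{thm:toda}]
The functions $\log\varrho_d$ are locally uniformly bounded, by
\eqref{eq:rn} and \eqref{eq:ratio}. For (i) it therefore suffices to find
the limits in the sense of distributions. The first limit follows from
\eqref{eq:mean} and the weak continuity of $\beta_t$. For the second, put
$\gamma_d(t,w)=d^{-1}\log\kappa_{\lceil td\rceil}(w)$. By \eqref{eq:rn},
\[
\log\varrho_d(t,w)=2\log\frac{\lceil td\rceil}{d}
+d\big(\gamma_d(t,w)-\gamma_d(t-1/d,w)\big).
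\]
Proposition~\ref{prop:kappa} shows that $\gamma_d\to\gamma$ locally
uniformly. We move the difference quotient onto a test function, and find
that the limit is $2\log t+\partial_t\gamma=\log(t^2c^2)$. This proves (i).
The differential equation for the limits follows from
Proposition~\ref{prop:hessian}, since both sides equal
$\partial_t^2\partial_w\partial_{\bar w}F$.

Let $\Phi(x)=x-1-\log x$. By (i), for every measurable set $A\subset K$,
\[
\int_A\Phi\Big(\frac{\varrho_d}{t^2c^2}\Big)\,\diff t\,\diffA\to
\int_A\Big(\frac{B}{c^2}-1\Big)\,\diff t\,\diffA .
\]
For $A=K\cap\calD$ the limit is $0$. On compact subsets of $(0,+\infty)$ we
have $\Phi(x)\asymp(x-1)^2$. So $\varrho_d\to t^2c^2$ in $L^2(A)$, and by
boundedness in every $L^p(A)$ with $p<+\infty$. This is (ii).

Suppose that a subsequence converges in measure to $\varrho$ on a set
$A\subset K$. By (i) and bounded convergence, both $\varrho=t^2B$ and
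$\log\varrho=\log(t^2c^2)$ almost everywhere on $A$. So $A\setminus\calD$ is
a null set, which is (iii).
\end{proof}

\subsection{Metrics of constant curvature}\label{ss:const}
Suppose that $g\ge1$ and that $\omega$ has constant curvature. On the
universal cover, let $\tilde D$ be the geodesic disk of area $t$ about a
lift $\tilde w$ of $w$. Let $q$ be the radial function which vanishes
outside $\tilde D$ and solves $\ddc q=t\delta_{\tilde w}-1_{\tilde D}\,\omega$.
It is negative in $\tilde D$. By the maximum principle, the lift of
$u_{t,w}$ is at most $q$, so $\Omega_{t,w}$ contains the image of
$\tilde D$.

If $\tilde D$ embeds in $X$, then $q$ competes in \eqref{eq:obst}, and
$\Omega_{t,w}$ is the embedded disk. The disk $|z|<R$ has Bergman kernel
$R^{-2}$ at its center. In the flat case $\omega=\diffA$ and $t=R^2$. In the
hyperbolic case $(g-1)\omega=(1-|z|^2)^{-2}\diffA$ and
$(g-1)t=R^2/(1-R^2)$. In both cases $\beta_t=(1/t+g-1)\,\omega$ at $w$, so
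that $\mu_t=\omega$ there.

If $\tilde D$ does not embed, then $\Omega_{t,w}$ contains a loop which is
not contractible in $X$. Such a domain is not of disk type. Indeed, by
Lemma~\ref{lem:bulk} it is relatively compact in a Stein surface
$X\setminus\{x_0\}$, and polar sets are removable for bounded holomorphic
functions. A conformal map onto $\Omega_{t,w}$ from a disk less a polar set
would therefore extend to a map from the whole disk into $X$, and would
contract the loop. Hence $\calD$ consists exactly of the pairs $(t,w)$ for
which $\tilde D$ embeds.

\section{Fluctuations of the Weierstrass divisor}\label{s:clt}

\subsection{The overlap of two osculating spaces}
In this section $d\to+\infty$ and $n/d\to t\in(0,1)$. We put
\[
\theta(w,\zeta):=t^{-1}\omega(\Omega_{t,w}\cap\Omega_{t,\zeta}),
\]
so that the kernel of Theorem~\ref{thm:clt} is $-\log(1-\theta)$.

\begin{prop}\label{prop:overlap}
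The function $\theta$ is continuous, and $\theta<1$ off the diagonal. We
have $\theta_d\to\theta$ uniformly on $X\times X$. For large $d$,
\begin{equation}\label{eq:separ2}
\dist(w,\zeta)^2\le C\big(1-\theta_d(w,\zeta)\big)+Cd^{-1},\qquad w,\zeta\in X.
\end{equation}
\end{prop}

\begin{proof}
For $0<s<1$ and $\lambda>0$, consider
\[
I_\lambda(s,w):=\int_{\Omega_{s,w}}\e^{\lambda u_{s,w}}\,\omega
=\int_X\e^{\lambda u_{s,w}}\,\omega-(1-s).
\]
This is continuous in $(s,w)$ by Lemma~\ref{lem:deriv}, and it decreases to
$0$ as $\lambda\to+\infty$. By Dini's theorem the convergence is locally
uniform. The indicator function of $\Omega_{s,w}$ is thus the locally
uniform limit in $L^1(\omega)$ of $1-\e^{\lambda u_{s,w}}$, and so it depends
continuously on $(s,w)$. In particular $\theta$ is continuous.

Suppose that $\theta(w,\zeta)=1$. Then the two domains agree up to a null
set. By \eqref{eq:HS}, the difference $u_{t,w}-u_{t,\zeta}$ is harmonic off
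$\{w,\zeta\}$, and it vanishes on a set of area $1-t$. So it vanishes
identically, and $w=\zeta$.

Write $\Omega_w=\Omega_{n/d,w}$, and let $b_w$ be the Bergman density of the
range of $\Pop_w$. Then $b-b_w$ is the Bergman density of $\calH_{n,w}$. By
\eqref{eq:growth},
\[
0\le\int_{\Omega_w}(b-b_w)\,\omega\le Cd\,I_d(n/d,w)=\ordo(d).
\]
Together with \eqref{eq:density} and the identity
$\int_Xb_w\,\omega=n=d\cdot\omega(\Omega_w)$, this shows that
\[
\|b_w/d-1_{\Omega_w}\|_{L^1(\omega)}\to0,
\]
uniformly in $w$. Let $\Top$ be the Toeplitz operator with symbol
$1_{\Omega_\zeta}$. Since $\Top^2\le\Top$,
\[
\|\Pop_\zeta-\Top\|_{\HS}^2\le
n-2\int_{\Omega_\zeta}b_\zeta\,\omega+\int_{\Omega_\zeta}b\,\omega=\ordo(d).
\]
By the Cauchy--Schwarz inequality, we obtain
\[
\tr(\Pop_w\Pop_\zeta)=\tr(\Pop_w\Top)+\ordo(d)
=\int_{\Omega_\zeta}b_w\,\omega+\ordo(d)
=d\cdot\omega(\Omega_w\cap\Omega_\zeta)+\ordo(d),
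\]
uniformly. Hence $\theta_d\to\theta$ uniformly. This gives \eqref{eq:separ2}
outside any fixed neighborhood of the diagonal. Near the diagonal we use
\eqref{eq:separ} and compactness.
\end{proof}

\subsection{The Gram--Schmidt process for two projections}
We now fix two points $w$ and $\zeta$, and follow the quantities
\[
y_k=y_k(w,\zeta):=k^{-2}\tr\big(\Qop_k(w)\Qop_k(\zeta)\big),
\qquad 0\le y_k\le1/k,
\]
as $k$ decreases from $n$ to $1$. We write $\E_k$ and $\Var_k$ for the
conditional expectation and variance given $s_{k+1},\dots,s_n$. The
constants in this subsection are absolute.

\begin{lem}\label{lem:step}
For $2\le k\le n$,
\[
\E_k\,y_{k-1}=y_k\big(1+y_k+\Ordo(k^{-2})\big),\qquad
\Var_k\,y_{k-1}\le Ck^{-2}y_k^2 .
\]
\end{lem}

\begin{proof}
Write $\Qop=\Qop_k(w)$, $\Qop'=\Qop_k(\zeta)$ and $x=\tr(\Qop\Qop')\le k$.
Let $e$ and $e'$ be the unit vectors in the directions of $\Qop s_k$ and
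$\Qop's_k$. The trace at the next step is
\[
\tilde x=x-\|\Qop'e\|^2-\|\Qop e'\|^2+|\langle e,e'\rangle|^2 .
\]
The vector $e$ is uniformly distributed on the unit sphere of the range of
$\Qop$. With $\Aop=\Qop\Qop'\Qop\ge0$, this gives
\[
\E_k\|\Qop'e\|^2=\frac xk,\qquad
\E_k\|\Qop'e\|^4=\frac{(\tr\Aop)^2+\tr\Aop^2}{k(k+1)}\le\frac{2x^2}{k^2}.
\]
The same holds for $\|\Qop e'\|$, and $|\langle e,e'\rangle|\le\|\Qop'e\|$.
Hence $\E_k(\tilde x-x)^2\le Cx^2/k^2$, which is the variance bound.

We claim that
\begin{equation}\label{eq:ee}
k^2\,\E_k|\langle e,e'\rangle|^2=x^2+\Ordo(x).
\end{equation}
For $k<10$ this follows from $\E_k|\langle e,e'\rangle|^2\le x/k$. For
$k\ge10$, we write $k^2|\langle e,e'\rangle|^2=|Z|^2N$, where
\[
Z=\langle\Qop s_k,\Qop's_k\rangle,\qquad
N=\frac{k}{\Gamma_k(w)}\cdot\frac{k}{\Gamma_k(\zeta)} .
\]
The Gaussian quadratic form $Z$ has mean $x$ and variance
$\|\Qop'\Qop\|_{\HS}^2=x$, and therefore $\E_k|Z-x|^4\le Cx^2$. Each factor
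of $N$ has mean $1+\Ordo(1/k)$, and lies within $\Ordo(k^{-1/2})$ of $1$ in
$L^4$. So $\E_kN=1+\Ordo(1/k)$ and $\E_k(N-1)^2=\Ordo(1/k)$. Consequently
\begin{align*}
\E_k|Z|^2N&=x^2\,\E_kN+2x\operatorname{Re}\E_k(Z-x)(N-1)+\E_k|Z-x|^2N\\
&=x^2+\Ordo\big(x^2k^{-1}+x^{3/2}k^{-1/2}+x\big).
\end{align*}
Since $x\le k$, this proves \eqref{eq:ee}. With $x=k^2y_k$, we obtain
\[
\E_k\,y_{k-1}=\frac{\E_k\tilde x}{(k-1)^2}
=y_k\,\frac{k^2-2k+k^2y_k+\Ordo(1)}{(k-1)^2}.
\]
This is the first assertion, because $y_k\le1/k$.
\end{proof}

\begin{lem}\label{lem:riccati}
There is a sequence $\epsilon_n\to0$ such that, if
$\theta_d=\theta_d(w,\zeta)$ satisfies $1-\theta_d\ge n^{-1/8}$, then
\[
\E\,\Big|\sum_{k=1}^ny_k+\log(1-\theta_d)\Big|+\E\sum_{k=1}^ny_k^2\le\epsilon_n .
\]
\end{lem}

\begin{proof}
We put
\[
\Pi_k=\prod_{j=k+1}^n(1-y_j),\qquad M_k=y_k\Pi_k=\Pi_k-\Pi_{k-1},
\]
so that $M_n=\theta_d/n$. Since $M_{k-1}=y_{k-1}(1-y_k)\Pi_k$ and
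$y_k^2\le k^{-2}$, Lemma~\ref{lem:step} gives
\[
\E_kM_{k-1}=M_k\big(1+\Ordo(k^{-2})\big),\qquad
\E_kM_{k-1}^2\le M_k^2\big(1+Ck^{-2}\big).
\]
By iteration, $\E M_k^2\le(1+C/k)M_n^2$ and $|\E M_k-M_n|\le CM_n/k$. Hence
$\E(M_k-M_n)^2\le C/(kn^2)$. As $\Pi_0=1-\sum_kM_k$, the triangle inequality
in $L^2$ shows that
\[
\E\big(\Pi_0-(1-\theta_d)\big)^2\le C/n .
\]
We also have $\E\sum_kM_k^2\le C/n$.

The event $|\Pi_0-(1-\theta_d)|>n^{-1/4}$ has probability $\Ordo(n^{-1/2})$.
The quantities to be estimated are always $\Ordo(\log n)$, so this event is
negligible. On its complement, for large $n$, we have
$\Pi_0\ge\frac12n^{-1/8}$ and $|\log\Pi_0-\log(1-\theta_d)|\le2n^{-1/8}$.
Moreover,
\[
y_k\le\frac{y_k}{1-y_k}=\frac{M_k}{\Pi_{k-1}}\le\frac{M_k}{\Pi_0}.
\]
For $0\le y<1$ we have $0\le-\log(1-y)-y\le y^2/(1-y)$. Therefore both
$\sum_ky_k^2$ and $|\sum_ky_k+\log\Pi_0|$ are at most
$4n^{1/4}\sum_kM_k^2$, which has expectation $\Ordo(n^{-3/4})$.
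\end{proof}

\subsection{The central limit theorem}
We use two standard results from probability. The first is the martingale
central limit theorem \cite[Section~3.2]{HH}. If the conditional variances in
a martingale difference array have sums which tend in probability to a
constant $\Sigma$, and the sums of the fourth moments tend to $0$, then the
row sums tend in law to the centered Gaussian of variance $\Sigma$. The
second is Gebelein's inequality \cite[Chapter~10]{Janson}. If $s$ is a
standard Gaussian vector and $\Qop,\Qop'$ are orthogonal projections, then
the correlation between a function of $\Qop s$ and a function of $\Qop's$
has modulus at most $\|\Qop\Qop'\|$.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Write $\nu=\ddc\psi$, which is a bounded multiple of $\omega$. Letting
$d\to+\infty$ in \eqref{eq:separ2}, we see that
\[
0\le-\log(1-\theta(w,\zeta))\le C-2\log\dist(w,\zeta).
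\]
So the kernel is integrable.

\medskip
\noindent{\sc Step 1.} We claim that
\begin{equation}\label{eq:L1}
\iint\E\,\Big|\sum_ky_k+\log(1-\theta)\Big|\;\omega\otimes\omega\to0,
\qquad
\iint\E\sum_ky_k^2\;\omega\otimes\omega\to0 .
\end{equation}
By \eqref{eq:separ2}, the set of pairs with $1-\theta_d<n^{-1/8}$ has
measure $\Ordo(n^{-1/8})$. Its contribution tends to $0$, because
$\sum_ky_k\le1+\log n$ and $\sum_ky_k^2\le2$. For the remaining pairs,
\eqref{eq:separ2} gives $-\log(1-\theta_d)\le C-2\log\dist(w,\zeta)$. So the
claim follows from Lemma~\ref{lem:riccati}, Proposition~\ref{prop:overlap}
and dominated convergence.

\medskip
\noindent{\sc Step 2.} We split each term of \eqref{eq:GS} as
\[
\log\Gamma_k(w)-\E\log\Gamma_k(w)=\frac{\Gamma_k(w)-k}{k}+h_k(w).
\]
Then $\E_kh_k(w)=0$, and \eqref{eq:gamma} gives $\E_kh_k(w)^2\le k^{-2}$. The
norm of $\Qop_k(w)\Qop_k(\zeta)$ is at most $\min\{1,k\sqrt{y_k}\}$. By
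Gebelein's inequality and the orthogonality of martingale differences,
\[
\E\Big(\sum_k\int_Xh_k\,\nu\Big)^2\le
C\sum_kk^{-2}\iint\E\min\{1,k\sqrt{y_k}\}\;\omega\otimes\omega .
\]
For each fixed $k$ the integral tends to $0$, by the second part of
\eqref{eq:L1}. By dominated convergence, the whole sum tends to $0$.

\medskip
\noindent{\sc Step 3.} In view of \eqref{eq:centered} and Step~2, it remains
to treat $\sum_kS_k$, where
\[
S_k=\langle\Aop_ks_k,s_k\rangle-\tr\Aop_k,\qquad
\Aop_k=\frac1k\int_X\Qop_k(w)\,\nu(w).
\]
Taken in the order $k=n,\dots,1$, these are martingale differences. We
diagonalize the self-adjoint operator $\Aop_k$, and find
\[
\E_kS_k^2=\tr\Aop_k^2=\iint y_k\;\nu\otimes\nu,\qquad
\E_kS_k^4\le9(\tr\Aop_k^2)^2\le C\iint y_k^2\;\omega\otimes\omega .
\]
By \eqref{eq:L1}, we have $\sum_k\E_kS_k^2\to\Sigma_t(\psi)$ in $L^1$, and
$\sum_k\E S_k^4\to0$. This gives the convergence of the variance. The
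martingale central limit theorem gives the convergence in law.

\medskip
\noindent{\sc Step 4.} We expand the logarithm, and obtain
\[
\Sigma_t(\psi)=\sum_{j\ge1}\frac1j\iint\theta^j\;\nu\otimes\nu
=\sum_{j\ge1}\frac1{jt^j}\,
\Big\|\int_X\big(1_{\Omega_{t,w}}\big)^{\otimes j}\,\nu(w)\Big\|_{L^2(X^j)}^2 .
\]
If this vanishes, then $\nu$ annihilates every product of functions of the
form $\theta(\cdot,\zeta)$. It also annihilates the constants. These
functions are continuous, and they separate points, because
$\theta(\zeta,\zeta)=1>\theta(w,\zeta)$ for $w\ne\zeta$. By the
Stone--Weierstrass theorem $\nu=0$, and so $\psi$ is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amini} O.~Amini, \emph{Equidistribution of Weierstrass points on
curves over non-Archimedean fields}, arXiv:1412.0926.

\bibitem{Ancona} M.~Ancona, \emph{Critical points of random branched
coverings of the Riemann sphere}, arXiv:1905.04043.

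\bibitem{Berman} R.~Berman, \emph{Bergman kernels and equilibrium measures
for ample line bundles}, arXiv:0704.1640.

\bibitem{Blocki} Z.~B\l ocki, \emph{Suita conjecture and the
Ohsawa--Takegoshi extension theorem}, Invent. Math. \textbf{193} (2013).

\bibitem{DM} P.~Deift and K.~T-R~McLaughlin, \emph{A continuum limit of the
Toda lattice}, Mem. Amer. Math. Soc. \textbf{131} (1998).

\bibitem{Demailly} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur
$\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une
vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{15} (1982).

\bibitem{GW} D.~Gayet and J.-Y.~Welschinger, \emph{What is the total Betti
number of a random real hypersurface?}, J. Reine Angew. Math. \textbf{689}
(2014).

\bibitem{Goodman} N.~R.~Goodman, \emph{The distribution of the determinant of
a complex Wishart distributed matrix}, Ann. Math. Statist. \textbf{34} (1963).

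\bibitem{GH} P.~Griffiths and J.~Harris, \emph{Principles of algebraic
geometry}, Wiley, 1978.

\bibitem{GZ} Q.~Guan and X.~Zhou, \emph{A solution of an $L^2$ extension
problem with an optimal estimate and applications}, Ann. of Math.
\textbf{181} (2015).

\bibitem{HH} P.~Hall and C.~C.~Heyde, \emph{Martingale limit theory and its
application}, Academic Press, 1980.

\bibitem{HW} H.~Hedenmalm and A.~Wennman, \emph{Off-spectral analysis of
Bergman kernels}, Comm. Math. Phys. \textbf{373} (2020); arXiv:1805.00854.

\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge
University Press, 1997.

\bibitem{KR} C.~Klein and K.~Roidot, \emph{Numerical study of the long
wavelength limit of the Toda lattice}, arXiv:1404.2593.

\bibitem{KMZ} I.~Krichever, A.~Marshakov and A.~Zabrodin, \emph{Integrable
structure of the Dirichlet boundary problem in multiply-connected domains},
Comm. Math. Phys. \textbf{259} (2005).

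\bibitem{Krishnapur} M.~Krishnapur, \emph{From random matrices to random
analytic functions}, Ann. Probab. \textbf{37} (2009).

\bibitem{LL} P.~D.~Lax and C.~D.~Levermore, \emph{The small dispersion limit
of the Korteweg--de Vries equation I--III}, Comm. Pure Appl. Math.
\textbf{36} (1983).

\bibitem{Mumford} D.~Mumford, \emph{Curves and their Jacobians}, University
of Michigan Press, 1975.

\bibitem{Neeman} A.~Neeman, \emph{The distribution of Weierstrass points on a
compact Riemann surface}, Ann. of Math. \textbf{120} (1984).

\bibitem{Olsen} B.~A.~Olsen, \emph{On higher order Weierstrass points}, Ann.
of Math. \textbf{95} (1972).

\bibitem{Richman} D.~H.~Richman, \emph{The distribution of Weierstrass points
on a tropical curve}, arXiv:1809.07920.

\bibitem{RWN} J.~Ross and D.~Witt Nystr\"om, \emph{The Dirichlet problem for
the complex homogeneous Monge--Amp\`ere equation}, Proc. Sympos. Pure Math.
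\textbf{99} (2018); arXiv:1712.00405.

\bibitem{SchS} M.~Schiffer and D.~C.~Spencer, \emph{Functionals of finite
Riemann surfaces}, Princeton University Press, 1954.

\bibitem{SZ} B.~Shiffman and S.~Zelditch, \emph{Distribution of zeros of
random and quantum chaotic sections of positive line bundles}, Comm. Math.
Phys. \textbf{200} (1999).

\bibitem{SZ2} B.~Shiffman and S.~Zelditch, \emph{Number variance of random
zeros on complex manifolds, II: smooth statistics}, Pure Appl. Math. Q.
\textbf{6} (2010).

\bibitem{ST} M.~Sodin and B.~Tsirelson, \emph{Random complex zeroes, I.
Asymptotic normality}, Israel J. Math. \textbf{144} (2004).

\bibitem{Suita} N.~Suita, \emph{Capacities and kernels on Riemann surfaces},
Arch. Rational Mech. Anal. \textbf{46} (1972).

\bibitem{WZ} P.~B.~Wiegmann and A.~Zabrodin, \emph{Conformal maps and
integrable hierarchies}, Comm. Math. Phys. \textbf{213} (2000).

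\bibitem{WN} D.~Witt Nystr\"om, \emph{Transforming metrics on a line bundle
to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\end{thebibliography}

\end{document}
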